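\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ent}{\mathrm H}
\newcommand{\Inf}{\mathrm I}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\eps}{\varepsilon}

\title{\bf Roth's theorem in many variables\\ with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that if $A\subseteq\Z_p$ has no solution in distinct elements to an invariant linear equation in $k\ge4$ variables, then
$|A|\ll p\exp(-c(\log p)^{1/5}/\log\log p)$. The constants depend only on $k$, and not on the coefficients. The same estimate holds in $\{1,\dots,N\}$ for coefficients as large as $\exp((\log N)^{4/5})$.
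\end{abstract}

\section{Introduction}

By Roth's theorem \cite{Roth}, a subset of $\{1,\dots,N\}$ without three-term arithmetic progressions has density $o(1)$. Kelley and Meka \cite{KM} reduced this density to $\exp(-(\log N)^{c})$, and the exponent was later improved in \cite{BS,Raghavan}.

The same question can be asked for any invariant equation
\begin{equation}\label{eq}
a_1x_1+\dots+a_kx_k=0,\qquad a_1+\dots+a_k=0,
\end{equation}
with nonzero coefficients. Call a set \emph{solution-free} if it contains no solution of \eqref{eq} with $x_1,\dots,x_k$ pairwise distinct. When only one coefficient is negative, Behrend's construction \cite{Behrend} gives solution-free sets of density $\exp(-O(\sqrt{\log N}))$. In the other direction, Schoen and Shkredov \cite{SSh} obtained for $k\ge6$ a bound of the form
\[
|A|\ll N\exp\big(-c(\log N/\log\log N)^{1/6}\big),\qquad c=c(a_1,\dots,a_k).
\]
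(This is the statement in the preprint; the published version has exponent $1/7$.) Schoen and Sisask \cite{SSi} extended bounds of this shape to $k\ge4$. Better exponents for longer equations are given in \cite{Kos} and \cite{KS}; the latter states $1/5$ for $k\ge8$.

In these results the equation is fixed. Each step of the iteration shrinks a Bohr set by a factor at least as large as the coefficients, so the bounds deteriorate as the coefficients grow. They give nothing for a typical equation modulo a prime $p$, whose coefficients are as large as a power of $p$. For three variables, Pilatte \cite{Pilatte} proved a density bound $(\log p)^{-1-c}$ which does not depend on the coefficients.

Our purpose is to remove the dependence on the coefficients from the theorem of Schoen and Shkredov, while raising its exponent and allowing four variables.

\begin{theorem}\label{t:main}
Let $k\ge4$, let $p\ge17$ be a prime, and let $a_1,\dots,a_k$ be any nonzero elements of $\Z_p$ with sum zero. If $A\subseteq\Z_p$ is solution-free, then
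\[
|A|\le C\exp\Big(-c\,\frac{(\log p)^{1/5}}{\log\log p}\Big)\,p,
\]
where $c,C>0$ depend only on $k$.
\end{theorem}

In the integers the coefficients cannot be unrestricted. If $a_1=1$ and $a_2=\dots=a_{k-1}=N$, then \eqref{eq} forces $x_1\equiv x_k\pmod N$, and the whole of $\{1,\dots,N\}$ is solution-free. We obtain the following explicit dependence.

\begin{theorem}\label{t:int}
Let $k\ge4$ and $N\ge16$. Let $a_1,\dots,a_k$ be nonzero integers with sum zero, and put $M=\sum|a_i|$. If $A\subseteq\{1,\dots,N\}$ is solution-free and $|A|=\alpha N>0$, then
\begin{align}
\log(2/\alpha)&\ge c\min\Big\{\frac{(\log N)^{1/5}}{\log\log N},\ \frac{\log N}{\log M}\Big\},\label{int1}\\
\log(2/\alpha)&\ge c\Big(\frac{\log N}{(\log\log N)^5\log M}\Big)^{1/3},\label{int2}
\end{align}
where $c>0$ depends only on $k$.
\end{theorem}

Estimate \eqref{int2} is a by-product of the proof. It gives the exponent $1/3-o(1)$ for every fixed equation in at least four variables. Estimate \eqref{int1} has the following immediate consequence.

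\begin{corollary}
If $k\ge4$ and $\sum|a_i|\le\exp((\log N)^{4/5})$, then every solution-free $A\subseteq\{1,\dots,N\}$ satisfies
\[
|A|\le2\exp\Big(-c\,\frac{(\log N)^{1/5}}{\log\log N}\Big)N,\qquad c=c(k)>0.
\]
\end{corollary}

The proof is a density increment argument with two ingredients.

The first is an almost-periodicity theorem for a sum of two random variables, in the tradition of Croot and Sisask \cite{CS} and Sanders \cite{Sanders}. For sets of densities $e^{-\Delta}$ and $e^{-L}$ it uses $\Delta L$ frequencies, up to factors of $\log\log p$. Cubic bounds for two summands were recently proved by Fei \cite{Fei} and by Hosseini, Kelley and Lovett \cite{HKL}. Quadratic bounds for more summands in bounded characteristic appear in \cite{HKL,PRS}. We take from Fei the resampling distribution and the martingale behind Lemma~\ref{l:mart}. We combine them with Konyagin's idea, described in \cite{Survey}, that almost-periods already found make later samples cheaper. The outcome is that the density can be multiplied by $e^g$ at a cost of about $gL$ frequencies.

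The second ingredient deals with the coefficients. Rather than shrinking a Bohr set, we add dilates of its frequencies. Since dilations commute, the rank grows only polynomially; this observation is used in \cite{Pilatte}. We reduce to four coefficients with sum zero, for which the growth is quadratic.

Section~\ref{s:not} fixes the notation. In Section~\ref{s:bohr} we introduce smooth Bohr weights and prove a local form of Chang's lemma. The almost-periodicity theorem is proved in Section~\ref{s:ap} and converted into a density increment in Section~\ref{s:inc}. Section~\ref{s:main} contains the proofs of Theorems~\ref{t:main} and~\ref{t:int}. In the last section we discuss the remaining gap to Behrend's bound.

\section{Notation}\label{s:not}

Logarithms are natural. We assume that $p$ is sufficiently large in terms of $k$, and put
\[
n=\log p,\qquad \ell=\log\log p,\qquad K=n^{10}.
\]
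The symbol $o(1)$ refers to $p\to\infty$. Implied constants are absolute until Section~\ref{s:main}, where they may depend on $k$. We write $e_\gamma(x)=e^{2\pi i\gamma x/p}$, and $\|t\|$ is the distance from $t$ to the nearest integer.

All random variables take finitely many values. We denote entropy by $\Ent$, mutual information by $\Inf$, relative entropy by $\KL$, and total variation distance by $\TV$. Besides the chain rule and Pinsker's inequality $2\TV^2\le\KL$ (see \cite{CT}), we use three standard facts.

The variational inequality states that for probability measures $P,Q$ and a real function $\phi$,
\begin{equation}\label{DV}
\E_P\phi\le\KL(P\|Q)+\log\E_Qe^{\phi}.
\end{equation}
The inequality of Kaimanovich--Vershik and Madiman \cite{KV,Madiman} states that for independent $X,Y,Z$ in an abelian group,
\begin{equation}\label{KV}
\Ent(X+Y+Z)-\Ent(X+Y)\le\Ent(X+Z)-\Ent(X).
\end{equation}
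Finally, by Hoeffding's lemma \cite{Hoeffding}, an average $F$ of $m$ independent $[0,1]$-valued variables satisfies
\begin{equation}\label{Hoef}
\E e^{\theta(F-\E F)}\le e^{\theta^2/(8m)}\qquad(\theta\in\mathbb R).
\end{equation}

\section{Basic properties of Bohr weights}\label{s:bohr}

We replace Bourgain's regular Bohr sets \cite{Bourgain} by weights which change slowly at every point.

\begin{definition}
A \emph{gauge} $\nu$ is a finite list of pairs $(\gamma_j,R_j)$ with $\gamma_j\in\Z_p$ and $R_j\ge1$. We put
\[
\nu(x)=\max_jR_j\|\gamma_jx/p\|,\qquad |\nu|=\sum_j\log(2R_j),
\]
both being zero for the empty list. The \emph{Bohr weight} of $\nu$ is the probability measure $w_\nu(x)=e^{-\nu(x)}/Z_\nu$ on $\Z_p$, where $Z_\nu=\sum_xe^{-\nu(x)}\ge1$.
\end{definition}

The function $\nu$ is even and subadditive. The functions $K\nu$, $x\mapsto\nu(bx)$, and maxima of gauges are regarded as gauges in the obvious way. By $U_\nu$ we mean a random variable with law $w_\nu$, independent of everything else. For a random variable $V$ and a set $A$ we write
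\[
D_\nu(V)=\KL(V\|w_\nu)=\log Z_\nu+\E\nu(V)-\Ent(V),\qquad
\delta(A,\nu)=\max_x\Prob(x+U_\nu\in A).
\]
Averaging over $x$ shows that $\delta(A,\nu)\ge|A|/p$.

\begin{lemma}\label{l:basic}
Let $\nu$ be a gauge.
\begin{enumerate}
\item[(i)] $w_\nu(x+t)\ge e^{-\nu(t)}w_\nu(x)$ for all $x,t$. Hence $\TV(U_\nu+t,U_\nu)\le\nu(t)$.
\item[(ii)] $w_\nu(x)\le e^{1+|\nu|}/p$ for all $x$.
\item[(iii)] $\E\nu(V)\le D_\nu(V)+n$ for every $V$, and $\Prob(\nu(U_\nu)>5n)\le p^{-4}$.
\item[(iv)] $D_\nu(V+S)+\Ent(V+S)-\Ent(V)\le D_\nu(V)+\E\nu(S)$ for all $V,S$.
\item[(v)] If $\nu'\ge K\nu$ pointwise, then $w_\nu*w_{\nu'}\ge(1-n/K)w_\nu$ pointwise. Hence $\delta(A,\nu')\ge(1-n/K)\delta(A,\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (iv) follow from subadditivity. For (ii), divide the $j$th circle into $\lceil R_j\rceil\le2R_j$ equal arcs. Some $pe^{-|\nu|}$ or more points of $\Z_p$ fall in the same arc for every $j$, and their differences have gauge at most $1$. So $Z_\nu\ge pe^{-1-|\nu|}$. Part (iii) follows from $Z_\nu\ge1$ and $\Ent(V)\le n$. Finally, (i) and (iii) give
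\[
\E w_\nu(x-U_{\nu'})\ge(1-\E\nu(U_{\nu'}))w_\nu(x)\ge(1-n/K)w_\nu(x).\qedhere
\]
\end{proof}

The next lemma is an entropic form of Chang's lemma \cite{Chang}. Its proof follows the local version due to Sanders \cite{Sanders}.

\begin{lemma}\label{l:chang}
Let $U$ have law $w_\tau$ for a gauge $\tau$, let $W$ be any random variable on the same probability space, and put
\[
\Sigma=\big\{\gamma\in\Z_p:\ \E\big|\E[e_\gamma(U)\mid W]\big|^2\ge1/2\big\}.
\]
There is a set $\Gamma$ with $|\Gamma|\le23\,\Inf(U;W)$ such that for every $\gamma\in\Sigma$,
\begin{equation}\label{ann}
|1-e_\gamma(x)|\le10\tau(x)+30\sum_{\lambda\in\Gamma}\|\lambda x/p\|\qquad\text{for all }x\in\Z_p.
\end{equation}
\end{lemma}

\begin{proof}
For $\Gamma\subseteq\Sigma$ and complex numbers $\omega_\lambda$ with $|\omega_\lambda|\le1/4$, let
\[
P_\omega(x)=\prod_{\lambda\in\Gamma}\big(1+\operatorname{Re}\omega_\lambda e_\lambda(x)\big).
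\]
Choose $\Gamma$ maximal subject to $\E P_\omega(U)\le e^{|\Gamma|/20}$ for all such $\omega$. The empty set has this property.

Conditionally on $W$, apply \eqref{DV} to $\log P_\omega$ with $\omega_\lambda=\frac14\overline{\E[e_\lambda(U)\mid W]}$, and then average over $W$. Since $\log(1+u)\ge u-u^2$ for $|u|\le1/4$, we get
\[
\frac12\Big(\frac14-\frac1{16}\Big)|\Gamma|\le\Inf(U;W)+\frac{|\Gamma|}{20}.
\]
This gives the bound on $|\Gamma|$.

Inequality \eqref{ann} is clear for $\gamma\in\Gamma$. If $\gamma\in\Sigma\setminus\Gamma$, maximality provides $\omega$ and $\omega_\gamma$ with
\[
\E P_\omega(U)\big(1+\operatorname{Re}\omega_\gamma e_\gamma(U)\big)>e^{(|\Gamma|+1)/20}\ge e^{1/20}\,\E P_\omega(U).
\]
Thus the probability measure $\mu$ proportional to $P_\omega w_\tau$ satisfies $|\E_\mu e_\gamma|\ge1/5$. Put $u=\tau(x)+3\sum_{\lambda\in\Gamma}\|\lambda x/p\|$. Translation by $x$ changes the logarithm of the $\lambda$th factor of $P_\omega$ by at most $(2\pi/3)\|\lambda x/p\|$, so $\mu(y+x)\ge e^{-u}\mu(y)$ for all $y$. Therefore
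\[
\tfrac15|1-e_\gamma(x)|\le\sum_y|\mu(y+x)-\mu(y)|\le2u.\qedhere
\]
\end{proof}

\section{A variant of Fei's theorem}\label{s:ap}

The aim of this section is the following result.

\begin{theorem}\label{t:ap}
Let $\nu$ be a gauge, $\tau=K^2\nu$, $L,\Delta\ge1$ and $0<\eps<1$. Let $X,Y$ be independent, with $D_{K\nu}(X)\le L$ and $D_\nu(Y)\le\Delta$. Then there are a random variable $S$, independent of $(X,Y)$, and a set $\Gamma$ with $|\Gamma|\ll\eps^{-2}\ell^2L\Delta$ such that
\begin{enumerate}
\item[(a)] $\TV(X+Y+S,\,X+Y)\le\eps$;
\item[(b)] $S$ is a sum of at most $16n$ variables, not necessarily independent, each with law $w_\tau$;
\item[(c)] every $\gamma$ with $|\E e_\gamma(S)|>1/p$ satisfies \eqref{ann}.
\end{enumerate}
\end{theorem}

Let $U,y_1,\dots,y_q$ be independent $\Z_p$-valued variables. We call $W=(U+y_1,\dots,U+y_q)$ an \emph{observation} of $U$, with \emph{samples} $y_i$. Let $U'$ be a conditionally independent copy of $U$ given $W$. We call $t=U'-U$ the \emph{step} of $W$. It is symmetric, and
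\begin{equation}\label{fourier}
\E e_\gamma(t)=\E\big|\E[e_\gamma(U)\mid W]\big|^2.
\end{equation}
Put $y_i'=W_i-U'=y_i-t$. Since $(U',W)$ has the same law as $(U,W)$, the tuple $(y_i')$ has the same law as $(y_i)$.

We need two lemmas. The first is an entropic version of the martingale estimate in \cite{Fei}.

\begin{lemma}\label{l:mart}
Suppose that $m$ of the samples in $W$ have the law of $Y$. Let $S$ be the sum of $r$ independent copies of the step of $W$, and let $X,Y,S$ be independent. Then
\[
\TV(X+Y+S,\,X+Y)^2\le\frac r{2m}\big(\Ent(X+S)-\Ent(X)\big).
\]
\end{lemma}

\begin{proof}
Let the samples in question be $y_1,\dots,y_m$. Fix $f:\Z_p\to[0,1]$ and put $g(x)=\E f(x+Y)$. Take $r$ independent copies $\xi_j=(t_j,(y_{ji})_i,(y'_{ji})_i)$ of $(t,(y_i),(y_i'))$, independent of $X$. Put $x_j=X+t_1+\dots+t_j$ and
\[
B=\sum_{j=1}^r\Big(\frac1m\sum_{i=1}^mf(x_j+y'_{ji})-g(x_j)\Big).
\]
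We have $x_j+y'_{ji}=x_{j-1}+y_{ji}$, and $y_{ji}$ is independent of $x_{j-1}$. So the expectation telescopes:
\[
\E B=\E g(x_0)-\E g(x_r)=\E f(X+Y)-\E f(X+Y+S).
\]

Now regard $B$ as a function of $(x_r,\xi_1,\dots,\xi_r)$, using $x_j=x_r-t_{j+1}-\dots-t_r$. Let $P$ be the law of this tuple, and let $Q$ be the product of the law of $x_r$ and the law of $(\xi_1,\dots,\xi_r)$. Then
\[
\KL(P\|Q)=\Inf(x_r;\xi_1,\dots,\xi_r)=\Ent(X+S)-\Ent(X).
\]
The $j$th term of $B$ does not involve $\xi_1,\dots,\xi_{j-1}$. Under $Q$, given $x_r,\xi_{j+1},\dots,\xi_r$, it is a centred average of $m$ independent $[0,1]$-valued variables. Integrating out $\xi_1,\dots,\xi_r$ in this order and using \eqref{Hoef}, we find that $\E_Qe^{\theta B}\le e^{\theta^2r/(8m)}$. By \eqref{DV},
\[
\theta\,\E B\le\Ent(X+S)-\Ent(X)+\frac{\theta^2r}{8m}
\]
for every real $\theta$. Choose $\theta=4m\,\E B/r$ and take the supremum over $f$.
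\end{proof}

The second lemma bounds the information carried by new samples.

\begin{lemma}\label{l:cost}
Let $W$ be an observation of $U$ with step $t$, and obtain $W^*$ from $W$ by adding $m$ new independent samples with the law of $Y$. Then, with $Y$ independent of $t$,
\[
\Inf(U;W^*)-\Inf(U;W)\le m\big(\Ent(Y+t)-\Ent(Y)\big).
\]
\end{lemma}

\begin{proof}
By the chain rule and subadditivity, the left side is at most $m(\Ent(U+Y\mid W)-\Ent(Y))$. Given $W$, the variable $U'$ is independent of $U+Y$. Hence
\[
\Ent(U+Y\mid W)\le\Ent(U+Y-U'\mid W)\le\Ent(Y-t)=\Ent(Y+t).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ap}]
Choose an integer $s$ with $2n\le2^s<4n$, and put $m=\lceil s^2L/\eps^2\rceil$. Let $U$ have law $w_\tau$. Let $W_0$ be the empty observation, $t_0$ its step, and $Y_0=Y$. For $j=1,\dots,s$ proceed as follows:
\begin{itemize}
\item obtain $W_j$ from $W_{j-1}$ by adding $2^jm$ new samples with the law of $Y_{j-1}$;
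\item let $t_j$ be the step of $W_j$, and let $S_j$ be a sum of $2^j$ new independent copies of $t_j$;
\item put $Y_j=Y_{j-1}+S_j$.
\end{itemize}
Let $S=S_1+\dots+S_s$. It consists of fewer than $8n$ steps, and $w_\tau$ is symmetric, so (b) holds.

By Lemma~\ref{l:basic}(iii), each of $t_0$, $S_j$ and $S$ has expected $K\nu$-value at most $16n^2/K\le1$. So Lemma~\ref{l:basic}(iv) gives
\begin{equation}\label{budget}
\Ent(X+S_j)-\Ent(X)\le2L,\qquad \Ent(Y+t_0)-\Ent(Y)\le2\Delta,\qquad \Ent(Y_s)-\Ent(Y)\le2\Delta.
\end{equation}
By Lemma~\ref{l:mart} we have $\TV(X+Y_j,X+Y_{j-1})\le\sqrt{L/m}\le\eps/s$. Summing over $j$ proves (a).

By \eqref{KV}, successive additions of independent copies of $t_j$ increase the entropy by nonincreasing amounts. Hence for $j\ge1$,
\[
\Ent(Y_j+t_j)-\Ent(Y_j)\le2^{-j}\big(\Ent(Y_j)-\Ent(Y_{j-1})\big).
\]
The factor $2^{-j}$ offsets the growing number of samples. Indeed, Lemma~\ref{l:cost} and \eqref{budget} give
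\[
\Inf(U;W_s)\le2m\cdot2\Delta+\sum_{j=1}^{s-1}2^{j+1}m\cdot2^{-j}\big(\Ent(Y_j)-\Ent(Y_{j-1})\big)\le8m\Delta.
\]
Apply Lemma~\ref{l:chang} to $(U,W_s)$. It gives $\Gamma$ with $|\Gamma|\ll m\Delta\ll\eps^{-2}\ell^2L\Delta$. If $\gamma\notin\Sigma$, then \eqref{fourier} shows that $|\E e_\gamma(S)|\le|\E e_\gamma(S_s)|\le2^{-2^s}\le1/p$. This proves (c).
\end{proof}

\section{The density increment}\label{s:inc}

Throughout this section $\nu$ is a gauge, $A\subseteq\Z_p$ satisfies $\alpha=\Prob(U_\nu\in A)\ge1/p$, and $Y$ has law $w_\nu$ conditioned on $A$. Thus $D_\nu(Y)=\log(1/\alpha)\le n$. For a set $\Gamma$ we define the gauge
\[
\nu_\Gamma(x)=\max\Big\{K^3\nu(x),\ K\max_{\lambda\in\Gamma}\|\lambda x/p\|\Big\}.
\]

\begin{lemma}\label{l:dens}
Let $S$ be independent of $Y$. Suppose that $S$ and $\Gamma$ satisfy (b) and (c) of Theorem~\ref{t:ap}, and that $|\Gamma|\le n^3$. Then
\[
\Ent(Y+S)-\Ent(Y)\ge-\log\delta(A,\nu_\Gamma)-o(1).
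\]
\end{lemma}

\begin{proof}
Let $S'$ be an independent copy of $S$, and put $\phi(z)=\Prob(z-S'\in A)$ and $F(z)=\Prob(Y+z\in A)$. Given $Y+S=z$, the variable $S$ lies in $z-A$, a set of unconditional probability $\phi(z)$. By this and Jensen's inequality,
\begin{equation}\label{collide}
\Ent(Y+S)-\Ent(Y)=\Inf(S;Y+S)\ge-\E\log\phi(Y+S)\ge-\log\E F(S-S').
\end{equation}

Let $h=1_A\sqrt{w_\nu}$ and $G(z)=\alpha^{-1}\sum_xh(x)h(x+z)$. Both $F$ and $G$ take values in $[0,1]$. By Lemma~\ref{l:basic}(i), the values $F(z)$ and $G(z)$ differ by a factor of at most $e^{\nu(z)/2}$. Let $V,V'$ be independent with law $w_{\nu_\Gamma}$, and let $T$ be either $S-S'$ or $V-V'$. By (b) and Lemma~\ref{l:basic}(iii), we have $\nu(T)\le160n^2/K^2$ outside an event of probability at most $32np^{-4}$. Therefore
\begin{equation}\label{compare}
\E F(T)=(1+o(1))\E G(T)+O(p^{-3}).
\end{equation}

As $G$ is an autocorrelation with $G(0)=1$, we can write $G=\sum_\gamma\beta_\gamma e_\gamma$ with $\beta_\gamma\ge0$ and $\sum\beta_\gamma=1$. If $|\E e_\gamma(S)|>1/p$, then (c) and Lemma~\ref{l:basic}(iii) give
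\[
\E|1-e_\gamma(V)|\le(10+30|\Gamma|)n/K=o(1).
\]
Consequently
\[
\E G(S-S')=\sum_\gamma\beta_\gamma|\E e_\gamma(S)|^2\le(1+o(1))\E G(V-V')+p^{-2}.
\]
Conditioning on $Y$ and $V'$ shows that $\E F(V-V')\le\delta(A,\nu_\Gamma)$. Also $\delta(A,\nu_\Gamma)\ge1/p$. So \eqref{compare} yields $\E F(S-S')\le(1+o(1))\delta(A,\nu_\Gamma)$, and \eqref{collide} completes the proof.
\end{proof}

Repeated use of Theorem~\ref{t:ap} now makes the number of frequencies proportional to the gain in density.

\begin{proposition}\label{p:inc}
Let $1\le L\le n$, and let $X$ be independent of $Y$ with $D_{K\nu}(X)\le L$. Suppose that $\TV(X+Y,U_\nu)\ge1/4$. Then there are $g\ge1/50$ and a set $\Gamma$ such that
\[
|\Gamma|\ll gL\ell^4\qquad\text{and}\qquad\delta(A,\nu_\Gamma)\ge e^g\alpha.
\]
\end{proposition}

\begin{proof}
Put $J=\lceil2\ell\rceil$, $\eps=1/(10J)$ and $Y^{(0)}=Y$. Given $Y^{(i)}$, let $\Delta_i=D_\nu(Y^{(i)})$. For $i<J$ apply Theorem~\ref{t:ap} to $X$ and $Y^{(i)}$ with $\Delta=\Delta_i+1$. This gives $S^{(i)}$, which we take independent of all earlier variables, and a set $\Gamma_i$ with
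\[
|\Gamma_i|\ll\ell^4L(\Delta_i+1).
\]
Put $Y^{(i+1)}=Y^{(i)}+S^{(i)}$. We have $\sum_i\E\nu(S^{(i)})=o(1)$, so Lemma~\ref{l:basic}(iv) gives $\Delta_i\le n+o(1)$. In particular $|\Gamma_i|\le n^3$.

For every $i\le J$ we have $\TV(X+Y^{(i)},U_\nu)\ge1/4-1/10$. On the other hand $\TV(X+U_\nu,U_\nu)\le\E\nu(X)\le2n/K$. Hence $\TV(Y^{(i)},U_\nu)\ge1/7$, and Pinsker's inequality gives $\Delta_i\ge1/25$. Since $2^{-J}\Delta_0=o(1)$, there is $i<J$ with $\Delta_{i+1}\ge\Delta_i/2$.

For this $i$, note that $\Ent(Y^{(i+1)})\ge\Ent(Y+S^{(i)})$. Lemma~\ref{l:basic}(iv) and Lemma~\ref{l:dens} give
\[
\Delta_{i+1}\le\log\frac1\alpha-\big(\Ent(Y+S^{(i)})-\Ent(Y)\big)+o(1)\le\log\frac{\delta(A,\nu_{\Gamma_i})}{\alpha}+o(1).
\]
Take $g=\Delta_{i+1}/2$ and $\Gamma=\Gamma_i$. Then $g\ge1/50$ and $\Delta_i+1\ll g$, as required.
\end{proof}

\section{Proof of the main result}\label{s:main}

Let $a_1,\dots,a_k$ be nonzero elements of $\Z_p$ with sum zero. Some three of them have nonzero sum. Otherwise, as $k\ge4$, they would all equal one element $a$ with $3a=0$. After reordering, the four elements
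\[
b_1=a_1,\qquad b_2=a_2,\qquad b_3=a_3,\qquad b_4=a_4+\dots+a_k=-(b_1+b_2+b_3)
\]
are therefore nonzero. The following lemma is one step of the iteration.

\begin{lemma}\label{l:step}
Let $A\subseteq\Z_p$ be nonempty and solution-free. Let $\nu,\sigma$ be gauges such that
\begin{equation}\label{dom}
\sigma(b_ix)\ge K\nu(x)\qquad(x\in\Z_p,\ 1\le i\le4).
\end{equation}
Put $\alpha=\delta(A,\nu)$, and suppose that $k\log(2/\alpha)+1\le L\le n/4$ and
\begin{equation}\label{size}
|K^2\sigma|\le n/(4k).
\end{equation}
Then there are $i\le4$, $g\ge1/1000$ and a set $\Gamma$ with $|\Gamma|\ll gL\ell^4$ such that the gauge $\nu'(x)=\sigma_\Gamma(b_ix)$ satisfies $\delta(A,\nu')\ge e^g\alpha$.
\end{lemma}

\begin{proof}
Put $\nu_i(x)=\sigma(b_ix)$ for $i=1,2$, and $\nu_i(x)=K\sigma(b_ix)$ for $i=3,4$. Let $d_i(x)=\Prob(x+U_{\nu_i}\in A)$. If $\delta(A,\nu_i)\ge1.002\alpha$ for some $i$, then Lemma~\ref{l:basic}(v) gives the conclusion with $\Gamma=\emptyset$ and $g=1/1000$. So assume that $d_i<1.002\alpha$ everywhere.

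Choose $x_0$ with $\Prob(x_0+U_\nu\in A)=\alpha$. By \eqref{dom} and Lemma~\ref{l:basic}(v), we have $\E\sum_id_i(x_0+U_\nu)\ge(4-o(1))\alpha$. Hence there is a point at which every $d_i$ is at least $0.993\alpha$. The equation is invariant, so after translating $A$ we may assume that this point is $0$.

We place the last $k-3$ variables very close to one another. Define
\[
\nu_5(x)=K^2\max\{\sigma(b_4x),\sigma(a_4x),\dots,\sigma(a_kx)\}\ge K\nu_4(x).
\]
Take independent variables $x_1,x_2,x_3,u$ with laws $w_{\nu_1},w_{\nu_2},w_{\nu_3},w_{\nu_4}$, and $h=(h_4,\dots,h_k)$ with independent coordinates of law $w_{\nu_5}$. Put $x_j=u+h_j$ for $j\ge4$. By Lemma~\ref{l:basic}(v) we have $\Prob(x_4\in A)\ge\alpha/2$. Jensen's inequality then gives
\[
\Prob(x_4,\dots,x_k\in A)\ge(\alpha/2)^{k-3}.
\]
So the event $\mathcal E$ that all of $x_1,\dots,x_k$ lie in $A$ has probability at least $(\alpha/2)^k\ge p^{-1/4}$.

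Condition on $\mathcal E$. The four variables
\[
Y_1=a_1x_1,\qquad Y_2=a_2x_2,\qquad X_1=a_3x_3,\qquad X_2=\sum_{j\ge4}a_jx_j=b_4u+\sum_{j\ge4}a_jh_j
\]
remain independent. The law of $Y_i$ is $w_\sigma$ conditioned on $a_iA$, and $D_{K\sigma}(X_1)\le\log(2/\alpha)\le L$.

We claim that $D_{K\sigma}(X_2)\le L$ as well. The conditioned law of $(u,h)$ has relative entropy at most $L-1$ with respect to its original law. By the chain rule,
\[
\log Z_{\nu_4}+\E\nu_4(u)-\Ent(u\mid h)\le L-1\qquad\text{and}\qquad D_{\nu_5}(h_j)\le L-1.
\]
The second inequality and Lemma~\ref{l:basic}(iii) give $\E K\sigma(a_jh_j)\le2n/K$. Since $Z_{K\sigma}=Z_{\nu_4}$ and $\Ent(X_2)\ge\Ent(u\mid h)$, the first gives $D_{K\sigma}(X_2)\le L-1+2kn/K\le L$.

Suppose that $\TV(X_i+Y_i,U_\sigma)<1/4$ for both $i=1,2$. Let $P$ and $Q$ be the laws of $X_1+Y_1$ and $-(X_2+Y_2)$. Since $w_\sigma$ is symmetric, $\sum_z\min\{P(z),Q(z)\}\ge1/2$. By the Cauchy--Schwarz inequality,
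\begin{equation}\label{many}
\Prob\Big(\sum_ja_jx_j=0\ \Big|\ \mathcal E\Big)=\sum_zP(z)Q(z)\ge\frac1{4p}.
\end{equation}
Before conditioning on $\mathcal E$, the $x_j$ are independent given $u$. By \eqref{size} and Lemma~\ref{l:basic}(ii), each of them takes any value with conditional probability at most $ep^{-3/4}$. The equation determines any one variable from the others. So for $i\ne j$, the probability that $x_i=x_j$ and the equation holds is at most $e^2p^{-3/2}$. As $A$ is solution-free, the left side of \eqref{many} is at most $k^2e^2p^{-5/4}$. This is a contradiction.

Thus $\TV(X_i+Y_i,U_\sigma)\ge1/4$ for some $i\in\{1,2\}$. Apply Proposition~\ref{p:inc} to the set $a_iA$ and the gauge $\sigma$. We obtain $g_0\ge1/50$ and $\Gamma$ with $|\Gamma|\ll g_0L\ell^4$ and
\[
\delta(A,\nu')=\delta(a_iA,\sigma_\Gamma)\ge0.993\,e^{g_0}\alpha\ge e^{g_0/2}\alpha.
\]
Take $g=g_0/2$.
\end{proof}

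It remains to satisfy \eqref{dom} economically. For $\gamma\in\Z_p$, an integer $d\ge0$ and $R\ge1$, the \emph{block} $[\gamma,d,R]$ is the gauge consisting of the $\binom{d+2}2$ pairs
\[
(\gamma b_1^{e_1}b_2^{e_2}b_3^{e_3},\,R),\qquad e_1+e_2+e_3=d,\quad e_1,e_2,e_3\ge0.
\]
Put $b=b_1b_2b_3b_4$.

\begin{lemma}\label{l:block}
Let $\nu=[\gamma,d,R]$. Then \eqref{dom} holds for
\begin{enumerate}
\item[(A)] $\sigma=[\gamma/b,\ d+3,\ 3KR]$;
\item[(B)] $\sigma=[\gamma/b,\ d,\ M^3KR]$, if the $a_j$ are residues of integers with $\sum|a_j|\le M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a monomial $\mu$ of degree $d$ in $b_1,b_2,b_3$, write
\[
\gamma\mu x=(\gamma/b)\,\mu\,(b/b_i)\,(b_ix).
\]
Since $b_4=-(b_1+b_2+b_3)$, the element $b/b_i$ is, up to sign, a sum of at most three cubic monomials in $b_1,b_2,b_3$. The triangle inequality gives (A). In case (B), $b/b_i$ is the residue of an integer of absolute value at most $M^3$.
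\end{proof}

If $\nu$ is a maximum of blocks, we may apply either rule to each block and take the maximum. The resulting $\sigma$ satisfies \eqref{dom}. The gauge $\nu'$ supplied by Lemma~\ref{l:step} is again a maximum of blocks: each block $[\gamma,d,R]$ of $\sigma$ becomes $[\gamma b_i,d,K^3R]$, and each $\lambda\in\Gamma$ contributes a new block $[\lambda b_i,0,K]$.

\begin{proof}[Proof of Theorem \ref{t:main}]
By adjusting $C$, we may assume that $p$ is large and that $\alpha_0=|A|/p>0$. Put $L=k\log(2/\alpha_0)+1$. It suffices to prove that $n\ll L^5\ell^5$, so we may also assume that $L\le n/4$.

Start from the empty gauge. Apply rule (A) to every block and then Lemma~\ref{l:step}, and repeat for as long as \eqref{size} holds. Densities do not exceed $1$, so the gains $g_1,g_2,\dots$ satisfy $\sum g_j\le L$. There are therefore at most $1000L$ steps, and we reach a gauge $\sigma$ for which \eqref{size} fails.

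The number of blocks in this $\sigma$ is $O(\sum_jg_jL\ell^4)=O(L^2\ell^4)$. Each has degree $d\ll L$, and hence $O(L^2)$ frequencies. Each step multiplies $R$ by $3K^4$, so $\log(2K^2R)\ll L\ell$ in every block. Thus
\[
\frac n{4k}<|K^2\sigma|\ll L^2\ell^4\cdot L^2\cdot L\ell=L^5\ell^5.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:int}]
Both estimates are trivial, for small enough $c$, if $M>N$ or if $N$ is bounded in terms of $k$. Otherwise choose a prime $p$ with $MN<p\le2MN$. Then $n\asymp\log N$, the coefficients are nonzero modulo $p$, and $A$ is solution-free in $\Z_p$.

Start from the single block $\nu_0=[1,0,p/N]$. We have $\nu_0(x)=|x|/N$ for $|x|<p/2$, so $Z_{\nu_0}\le3N$ and $\delta(A,\nu_0)\ge\alpha/9$. Put $L=k\log(18/\alpha)+1$. We may assume that $L\le n/4$, and we iterate as above until \eqref{size} fails.

First, use rule (B) for the block descended from $\nu_0$ and rule (A) for all other blocks. The special block always has one frequency, with $\log(2K^2R)\ll L(\ell+\log M)$. Hence
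\[
n\ll L^5\ell^5+L\log M,
\]
which gives \eqref{int1}.

Second, use rule (B) for every block. Then there are $O(L^2\ell^4)$ frequencies in total, each with $\log(2K^2R)\ll L(\ell+\log M)$. Since $M\ge4$, we get $n\ll L^3\ell^5\log M$, which gives \eqref{int2}.
\end{proof}

\section{Behrend's exponent and large coefficients}

Behrend's construction for $x_1+\dots+x_{k-1}=(k-1)x_k$ shows that the exponent in Theorem~\ref{t:main} cannot exceed $1/2$. The natural goal is therefore the bound $|A|\ll p\exp(-c\sqrt{\log p})$ with $c=c(k)$. We have not proved this, even for a fixed equation, and we do not know whether it holds for arbitrary coefficients. Our argument also needs four variables, and says nothing about $k=3$.

Three factors make up the exponent $5$. A factor $L^2$ is the number of new frequencies; for total variation almost-periodicity of two summands this quadratic dependence cannot be avoided \cite[Theorem~4]{HKL}. A factor $L$ comes from shrinking the radii. The last factor $L^2$ counts the dilates in Lemma~\ref{l:block}(A), and it is the only one caused by large coefficients.

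\begin{thebibliography}{99}

\bibitem{Behrend} F.~A. Behrend, On sets of integers which contain no three terms in arithmetical progression, \emph{Proc. Nat. Acad. Sci. USA} 32 (1946), 331--332.

\bibitem{BS} T.~F. Bloom and O. Sisask, An improvement to the Kelley--Meka bounds on three-term arithmetic progressions, arXiv:2309.02353.

\bibitem{Bourgain} J. Bourgain, On triples in arithmetic progression, \emph{Geom. Funct. Anal.} 9 (1999), 968--984.

\bibitem{Chang} M.-C. Chang, A polynomial bound in Freiman's theorem, \emph{Duke Math. J.} 113 (2002), 399--419.

\bibitem{CT} T.~M. Cover and J.~A. Thomas, \emph{Elements of Information Theory}, 2nd ed., Wiley, 2006.

\bibitem{CS} E. Croot and O. Sisask, A probabilistic technique for finding almost-periods of convolutions, \emph{Geom. Funct. Anal.} 20 (2010), 1367--1396.

\bibitem{Fei} Y. Fei, Improved almost-periodicity bounds and the Bogolyubov--Ruzsa lemma, arXiv:2611.38354.

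\bibitem{Hoeffding} W. Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.

\bibitem{HKL} K. Hosseini, Z. Kelley and S. Lovett, Improvements and barriers on the Bogolyubov--Ruzsa theorem, arXiv:2612.03344.

\bibitem{KV} V.~A. Kaimanovich and A.~M. Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983), 457--490.

\bibitem{KM} Z. Kelley and R. Meka, Strong bounds for 3-progressions, \emph{Proc. FOCS 2023}, 933--973.

\bibitem{Kos} T. Ko\'sciuszko, Counting solutions to invariant equations in dense sets, arXiv:2306.08567.

\bibitem{KS} T. Ko\'sciuszko and T. Schoen, New bounds in the Bogolyubov--Ruzsa lemma, arXiv:2311.04125.

\bibitem{Madiman} M. Madiman, On the entropy of sums, \emph{Proc. IEEE Information Theory Workshop}, 2008.

\bibitem{Pilatte} C. Pilatte, New bound for Roth's theorem with generalized coefficients, arXiv:2111.03838.

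\bibitem{PRS} J. Polcyn, C. Reiher and T. Schoen, The last Schoen theorem, arXiv:2612.02101.

\bibitem{Raghavan} R. Raghavan, Improved bounds for 3-progressions, arXiv:2603.27045.

\bibitem{Roth} K.~F. Roth, On certain sets of integers, \emph{J. London Math. Soc.} 28 (1953), 104--109.

\bibitem{Sanders} T. Sanders, On the Bogolyubov--Ruzsa lemma, \emph{Anal. PDE} 5 (2012), 627--655.

\bibitem{Survey} T. Sanders, The structure theory of set addition revisited, \emph{Bull. Amer. Math. Soc.} 50 (2013), 93--127.

\bibitem{SSh} T. Schoen and I.~D. Shkredov, Roth's theorem in many variables, \emph{Israel J. Math.} 199 (2014), 287--308; arXiv:1106.1601.

\bibitem{SSi} T. Schoen and O. Sisask, Roth's theorem for four variables and additive structures in sums of sparse sets, \emph{Forum Math. Sigma} 4 (2016), e5; arXiv:1408.2568.

\end{thebibliography}

\end{document}
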